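\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{THEOREM}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\calo}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\lra}{\longrightarrow}

\title[Adjoint Bundles in Picard Number One]{On the Projective Normality of Adjoint Bundles in Picard Number One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mukai's conjecture on adjoint bundles is disproved for canonically polarized manifolds of Picard number one, in every dimension $n\ge 3$. The failure is exponential in $n$: there is an ample line bundle $A$ such that $K+(2^{n-1}+1)A$ is very ample but not projectively normal. All small deformations of the examples have the same property.
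\end{abstract}

\maketitle

\section{introduction}

A line bundle of degree at least $2g+1+p$ on a curve of genus $g$ satisfies property $N_p$ \cite{Gr}. Property $N_0$ is {\it projective normality}: the bundle $L$ is very ample and all the maps $S^jH^0(L)\to H^0(jL)$ are onto. Mukai proposed an extension of this theorem to surfaces. In arbitrary dimension, see \cite[\S 4]{EL}, \cite{BL}, \cite{CP}, it reads as follows.

\medskip
\noindent{\bf Mukai's conjecture.} {\it Let $X$ be a smooth complex projective $n$-fold, $A$ an ample and $B$ a nef line bundle. Then $K_X+mA+B$ satisfies $N_p$ for $m\ge n+2+p$.}
\medskip

Ein and Lazarsfeld \cite{EL} proved this for $A$ very ample, and Bangere and Lacini \cite{BL} treated the case in which $A$ is ample and base point free and $B=0$. Results for ruled varieties, for several classes of surfaces and for abelian varieties are found in \cite{Bu}, \cite{GP}, \cite{Pa}. Very recently Caucci and Park \cite{CP} gave counterexamples. They found a product of two curves on which $K+5A$ is not projectively normal and, for each $n\ge3$, a projective bundle over this surface on which $K+(n+2)A$ is not projectively normal.

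These varieties have Picard number at least three, and the construction depends on ample classes lying close to the boundary of the nef cone. Two questions are therefore natural. Does the conjecture hold when the Picard number is one? If not, can it be saved there by a moderately larger bound? For global generation a bound linear in $n$ is available \cite{Ha}, and a proof of the bound $n+1$ conjectured by Fujita \cite{Fu} has been announced in \cite{OA}.

Both questions are answered in the negative by the following theorem.

\begin{theo}\label{main}
Let $n\ge3$, let $s\ge1$ be odd, and put
\[
k=(n-1)2^{n-1}+(2^n-1)s-n.
\]
There is a smooth complex projective $n$-fold $X$ with the following properties.
\begin{itemize}
\item[a)] $\Pic(X)=\ZZ H\oplus(\ZZ/2)\eta$, where $H$ is ample and $H^n=1$. The base scheme of $|H|$ is a single reduced point.
\item[b)] $K_X=kH+(n+1)\eta$. In particular $K_X$ is ample.
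\item[c)] Let $A=H+n\eta$ and let $m$ be an integer, odd if $n$ is odd, such that
\[
n+2\le m\le 2^{n-1}+\frac n2 .
\]
Then $L=K_X+mA$ is very ample and not projectively normal. More precisely
\[
\dim\operatorname{coker}\bigl(S^2H^0(L)\to H^0(2L)\bigr)\ge\binom{2^n+2n-2m-1}{n-1}>0 .
\]
\item[d)] On every sufficiently small deformation of $X$ the bundle $A$ extends and {\rm c)} remains true.
\end{itemize}
\end{theo}

The variety $X$ is the quotient of a weighted complete intersection $X'$ by a fixed point free involution. For $s=1$ the first cases are listed below, where $1^n$ stands for $n$ weights equal to $1$.

\begin{center}
\small
\begin{tabular}{|c|c|c|c|c|}\hline
$n$ & weights & degrees of $X'$ & $k$ & largest $m$\\ \hline\hline
$3$ & $1^3,4,8,6,5$ & $16,12,10$ & $12$ & $5$\\ \hline
$4$ & $1^4,8,16,12,10,9$ & $32,24,20,18$ & $35$ & $10$\\ \hline
$5$ & $1^5,16,32,24,20,18,17$ & $64,48,40,36,34$ & $90$ & $17$\\ \hline
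$6$ & $1^6,32,64,48,40,36,34,33$ & $128,96,80,72,68,66$ & $217$ & $35$\\ \hline
\end{tabular}
\end{center}

The equations of $X'$ have the form $q_i(y)=f_i(x)$, and the involution changes the sign of the variables $y$. This is the shape of the classical construction of Enriques surfaces from three quadrics in $\PP^5$, see \cite[Ch.~VIII]{Be}. Every section of $L$ is odd in $y$, so every product of two sections vanishes in the Artinian ring $\CC[x]/(f)$. If $2L$ does not exceed the socle degree of this ring, $L$ cannot be projectively normal. The main point is to choose the $q_i$ so that the socle degree exceeds $2K_X$ by $2^n+n$ while $X$ remains smooth. This is done in section \ref{curve}. Parts a), b), c) are proved in section \ref{varieties} and part d) in section \ref{deformations}. Consequences for Mukai's conjecture are drawn in section \ref{mukai}.

The method does not decide the conjecture for surfaces of Picard number one, since the range in c) is empty for $n=2$. Nor does it decide whether in Picard number one there is any bound depending only on $n$.

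\section{Background material}

\subsection{NOTATION}
All varieties are defined over $\CC$, and line bundles are written additively. We put
\[
\Lambda=\ZZ\oplus\ZZ/2,\qquad G=\CC^*\times\{\pm1\},
\]
and identify $\Lambda$ with the character group of $G$. A $\Lambda$-grading of a ring is then the same as an action of $G$ on its spectrum. The two components of a degree $(w,\epsilon)\in\Lambda$ are called {\it weight} and {\it parity}.

\subsection{PROJECTIVE NORMALITY}
A very ample line bundle $L$ is {\it $2$-normal} if $S^2H^0(L)\to H^0(2L)$ is onto. For every $p\ge0$ property $N_p$ implies projective normality, and hence $2$-normality. Nothing else about $N_p$ is needed. Recall also that a line bundle $L$ on a projective variety is very ample if and only if $H^0(L)\to H^0(L|_\xi)$ is onto for every subscheme $\xi$ of length two.

\subsection{GRADED COMPLETE INTERSECTIONS}

\begin{lemma}\label{artin}
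Let $f_1,\dots,f_n\in\CC[x_1,\dots,x_n]$ be forms of degrees $d_1,\dots,d_n$ whose only common zero is the origin. Let $M=\CC[x]/(f_1,\dots,f_n)$ and $\sigma=\sum_i(d_i-1)$. Then
\[
\dim M_{\sigma-e}=\binom{e+n-1}{n-1}\qquad\text{for } 0\le e<\min_i d_i .
\]
\end{lemma}

\begin{proof}
The $f_i$ form a regular sequence, so the Hilbert series of $M$ is $\prod_i(1+t+\dots+t^{d_i-1})$. This polynomial is palindromic of degree $\sigma$. Hence $\dim M_{\sigma-e}=\dim M_e$, and $M_e=\CC[x]_e$ for $e<\min d_i$.
\end{proof}

The next result is Grothendieck's theorem on local complete intersections \cite[Exp.~XI, Cor.~3.14]{SGA}, combined with the fact that the class group of a normal positively graded $\CC$-algebra is unchanged by localization at the vertex \cite[\S 10]{Fo}.

\begin{theo}\label{ufd}
Let $R$ be a positively graded complete intersection with $R_0=\CC$, of dimension at least $4$, which is regular away from the vertex. Then $R$ is a unique factorization domain.
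\end{theo}

\subsection{FREE QUOTIENTS}
The following lemma is the $\Lambda$-graded form of standard facts on weighted complete intersections, for which see \cite{Mo}.

\begin{lemma}\label{quot}
Let $P=\CC[z_1,\dots,z_r]$ be $\Lambda$-graded, each $z_j$ being homogeneous of positive weight. Let $R=P/(F_1,\dots,F_c)$, where the $F_i$ form a homogeneous regular sequence, and assume $\dim R=n+1\ge4$. Assume that $U=\Spec R\setminus\{0\}$ is smooth and that $G$ acts freely on it. Then $X=U/G$ is a smooth connected projective $n$-fold. Moreover, if $\calo_X(\lambda)$ is the sheaf of functions of degree $\lambda$ on $U$, then:
\begin{itemize}
\item[i)] $H^0(\calo_X(\lambda))=R_\lambda$ and $H^i(\calo_X(\lambda))=0$ for $0<i<n$;
\item[ii)] $\lambda\mapsto\calo_X(\lambda)$ is an isomorphism $\Lambda\to\Pic(X)$, and $\calo_X(1,0)$ is ample;
\item[iii)] $K_X=\calo_X\bigl(\sum_i\deg F_i-\sum_j\deg z_j\bigr)$.
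\end{itemize}
\end{lemma}

\begin{proof}
The ring $R$ is Cohen--Macaulay and regular away from the vertex, so it is a normal domain. At each point of $U$ the weights of the nonvanishing coordinates are coprime. A Laurent monomial of weight one in these coordinates trivializes locally the map $U\to X'=\Proj R$. Thus this map is a principal $\CC^*$-bundle, $X'$ is smooth, and $\calo_{X'}(1)$ is an ample line bundle. The group $\{\pm1\}$ acts freely on $X'$ with quotient $X$. Therefore $X$ is smooth and projective, $\pi:U\to X$ is a principal $G$-bundle, and $\pi_*\calo_U=\bigoplus_\lambda\calo_X(\lambda)$ is a sum of line bundles. The bundle $\calo_X(1,0)$ is ample because it pulls back to $\calo_{X'}(1)$.

Since $R$ has depth $n+1$ at the vertex, $H^0(\calo_U)=R$ and $H^i(\calo_U)=0$ for $0<i<n$. This gives i).

The group $\Pic(X)$ consists of the $G$-linearized line bundles on $U$. By Theorem \ref{ufd} every line bundle on $U$ is trivial. The units of $R$ are constant, so the linearizations of the trivial bundle correspond bijectively to the characters of $G$. This gives ii).

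Finally $G$ acts trivially on its Lie algebra, so $\pi^*K_X\simeq K_U$ equivariantly. The bundle $K_U$ is generated by the residue of $dz_1\wedge\dots\wedge dz_r/F_1\cdots F_c$, which has degree $\sum\deg z_j-\sum\deg F_i$. Taking invariants gives iii).
\end{proof}

\section{A binomial curve}\label{curve}

From now on $n\ge3$ and an odd integer $s\ge1$ are fixed. Put
\[
b=b_0=2^{n-1},\qquad b_i=b+2^{n-i}s\quad(1\le i\le n).
\]
The largest of these numbers is $b_1=(s+1)b$. The integer $k$ of Theorem \ref{main} satisfies
\begin{equation}\label{k}
k+n=(n-1)b+(2^n-1)s=\sum_{i=1}^nb_i-b_0 .
\end{equation}
Let $y_0,\dots,y_n$ be variables with $\deg y_i=(b_i,1)$, and consider the binomials
\begin{equation}\label{q}
q_1=y_1^2-y_0^{2s+2},\qquad q_i=y_i^2-y_0y_{i-1}\quad(2\le i\le n).
\end{equation}
Since $2b_1=(2s+2)b_0$ and $2b_i=b_0+b_{i-1}$ for $i\ge2$, each $q_i$ is homogeneous of degree $(2b_i,0)$. Triangular systems of this kind are familiar from the theory of free, or telescopic, numerical semigroups \cite{BC}.

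\begin{lemma}\label{monomials}
For every $w>k+n$ and every $\epsilon\in\ZZ/2$ there is a monomial in $y_0,\dots,y_n$ of degree $(w,\epsilon)$. In particular the degrees of the $y_i$ generate $\Lambda$.
\end{lemma}

\begin{proof}
As $s$ is odd, there is an integer $r$ with $0\le r\le2^n-1$ and $sr\equiv w-\epsilon b \pmod{2^n}$. Then $N=(w-sr)/b$ is an integer congruent to $\epsilon$ modulo $2$. By \eqref{k} we have $w-sr>(n-1)b$, so $N\ge n$. Write $r=\sum_{i\in I}2^{n-i}$ with $I\subset\{1,\dots,n\}$. The monomial $y_0^{N-|I|}\prod_{i\in I}y_i$ has degree $(Nb+sr,N)=(w,\epsilon)$.
\end{proof}

\begin{lemma}\label{orbit}
Let $\Gamma=\{q_1=\dots=q_n=0\}\subset\CC^{n+1}\setminus\{0\}$. Then:
\begin{itemize}
\item[i)] no coordinate vanishes at a point of $\Gamma$;
\item[ii)] the Jacobian matrix of $q_1,\dots,q_n$ has rank $n$ along $\Gamma$;
\item[iii)] $G$ acts simply transitively on $\Gamma$.
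\end{itemize}
\end{lemma}

\begin{proof}
If $y_0=0$ the equations force all the $y_i$ to vanish. If $y_0\ne0$ they give successively $y_1\ne0,\dots,y_n\ne0$. This proves i). The matrix $(\partial q_i/\partial y_j)_{1\le i,j\le n}$ is triangular with diagonal entries $2y_i$, which proves ii).

By i) and Lemma \ref{monomials} the action of $G$ on $\Gamma$ is free. Every orbit meets the slice $y_0=1$, which consists of $2^n$ points. The kernel of the character $(b,1)$ has order $2b=2^n$ and acts freely on this slice, hence transitively. This proves iii).
\end{proof}

\section{The varieties and their adjoint embeddings}\label{varieties}

\subsection{CONSTRUCTION}
Let $x_1,\dots,x_n$ be further variables of degree $(1,0)$. For $1\le i\le n$ let $f_i\in\CC[x_1,\dots,x_n]$ be a general form of degree $2b_i$. In particular the only common zero of the $f_i$ is the origin. Put
\[
P=\CC[x_1,\dots,x_n,y_0,\dots,y_n],\qquad F_i=q_i(y)-f_i(x),
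\]
\[
R=P/(F_1,\dots,F_n),\qquad U=\Spec R\setminus\{0\}.
\]

\begin{lemma}\label{smooth}
The ring $R$ is a complete intersection of dimension $n+1$. The scheme $U$ is smooth, the $y_i$ have no common zero on it, and $G$ acts freely on it.
\end{lemma}

\begin{proof}
The ring $R/(x_1,\dots,x_n,y_0)=\CC[y_1,\dots,y_n]/(y_1^2,\dots,y_n^2)$ is Artinian. Hence $\dim R=n+1$ and the $F_i$ form a regular sequence. If $y=0$ at a point of $\Spec R$ then $f_i(x)=0$ for all $i$, so the point is the vertex.

The locus $x=0$ in $U$ is the curve $\Gamma$. By Lemma \ref{orbit}, along this locus $U$ is smooth and the action is free.

Let now $\Omega\subset\CC^{2n+1}$ be the open set $x\ne0$. The pairs $((x,y),(f_i))$ with $(x,y)\in\Omega$ and $q_i(y)=f_i(x)$ for all $i$ form an affine bundle over $\Omega$, hence a smooth variety. By generic smoothness its general fibre $U\cap\Omega$ over the space of the $(f_i)$ is smooth. If $(t,\pm1)\in G$ fixes a point of $U\cap\Omega$, then $t=1$ because $x\ne0$, and the sign is $+1$ because $y\ne0$.
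\end{proof}

Let $X=U/G$, $H=\calo_X(1,0)$ and $\eta=\calo_X(0,1)$.

\begin{prop}\label{invariants}
$X$ is a smooth projective $n$-fold satisfying {\rm a)} and {\rm b)} of Theorem \ref{main}.
\end{prop}

\begin{proof}
By Lemma \ref{smooth} we can apply Lemma \ref{quot}. It gives the Picard group and, in view of \eqref{k},
\[
K_X=\calo_X\Bigl(2\sum_{i=1}^nb_i-n-\sum_{i=0}^nb_i,\ n+1\Bigr)=\calo_X(k,n+1).
\]
The space $H^0(H)=R_{(1,0)}$ is spanned by $x_1,\dots,x_n$. By Lemma \ref{orbit} these $n$ sections cut out the single reduced point $o=\Gamma/G$. In particular $H^n=1$.
\end{proof}

For an integer $m$ let
\[
L_m=\calo_X(k+m,1).
\]
This is the line bundle of odd parity numerically equivalent to $K_X+mH$.

\subsection{FAILURE OF $2$-NORMALITY}

\begin{prop}\label{notnormal}
Let $n+2\le m\le2^{n-1}+n/2$. Then the cokernel of $S^2H^0(L_m)\to H^0(2L_m)$ has dimension at least $\binom{2^n+2n-2m-1}{n-1}>0$.
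\end{prop}

\begin{proof}
Put $\ell=k+m$. Setting $y=0$ defines a surjective homomorphism of graded rings
\[
\rho:R\lra R/(y_0,\dots,y_n)=\CC[x]/(f_1,\dots,f_n)=M .
\]
A monomial of odd parity contains some $y_i$. Hence $\rho$ vanishes on $H^0(L_m)=R_{(\ell,1)}$, and so on the image of $S^2H^0(L_m)$. On the other hand $\rho$ maps $H^0(2L_m)=R_{(2\ell,0)}$ onto $M_{2\ell}$. The cokernel therefore surjects onto $M_{2\ell}$.

By \eqref{k} the socle degree of $M$ is
\[
\sigma=\sum_{i=1}^n(2b_i-1)=2(k+n+b_0)-n=2k+2^n+n .
\]
Thus $2\ell=\sigma-e$ with $e=2^n+n-2m$. The bounds on $m$ give $0\le e<2^n<2b_i$ for $1\le i\le n$, and Lemma \ref{artin} concludes the proof.
\end{proof}

\subsection{VERY AMPLENESS}
We shall use the inequality
\begin{equation}\label{big}
k+n+1\ge 2b_0+b_1 .
\end{equation}
It follows from \eqref{k}, because $n\ge3$ gives $k+n+1\ge2b+(2b-1)s+1$, and this exceeds $2b_0+b_1=(s+3)b$ by $(b-1)(s-1)\ge0$.

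\begin{lemma}\label{spanned}
$L_m$ is globally generated for $m\ge n+1$.
\end{lemma}

\begin{proof}
By Lemma \ref{monomials} some monomial in the $y_i$ is a section of $L_m$, and by Lemma \ref{orbit} it does not vanish at $o$. At any other point some $x_j$ and some $y_i$ are nonzero. The section $y_ix_j^{k+m-b_i}$, which exists by \eqref{big}, does not vanish there.
\end{proof}

\begin{prop}\label{veryample}
$L_m$ is very ample for $m\ge n+2$.
\end{prop}

\begin{proof}
Assume that $H^0(L_m)\to H^0(L_m|_\xi)$ is not onto for some subscheme $\xi\subset X$ of length two. By Lemma \ref{spanned} the image is then spanned by a single nowhere vanishing section $u$. By the same lemma there is a section $t$ of $L_{m-1}=L_m-H$ which vanishes nowhere on $\xi$. We have $x_jt|_\xi=a_ju$ for suitable $a_j\in\CC$.

If all the $a_j$ were zero, $\xi$ would be contained in the base scheme of $|H|$, which is a reduced point. So we may assume $a_1\ne0$. Then $\xi$ lies in the affine open set $X_1=\{x_1\ne0\}$, and the functions $x_j/x_1$ are constant on $\xi$.

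Let $U_1\subset U$ be defined by $x_1=1$. Then $X_1$ is the quotient of $U_1$ by the free involution $y\mapsto-y$, and its coordinate ring is generated by the functions $x_j$ and $y_iy_{i'}$. Since $U_1\to X_1$ is \'etale, we can identify $\xi$ with a subscheme of $U_1$ mapping isomorphically onto it. Sections of $L_m$ become functions on $U_1$, and $u$ becomes a unit of $\calo_\xi$.

By \eqref{big}, all the functions $y_i$ and $y_0^2y_i$ come from sections of $L_m$, obtained by multiplying them by powers of $x_1$. Hence on $\xi$ we have
\[
y_i=c_iu,\qquad y_0^2y_i=c_i'u\qquad(c_i,c_i'\in\CC).
\]
The vector $c=(c_0,\dots,c_n)$ is not zero, by Lemma \ref{smooth}. It follows that $y_0^2$ is constant on $\xi$. As the $x_j$ are constant on $\xi$, the equations $F_i=0$ show that
\[
y_1^2=(y_0^2)^{s+1}+f_1(x)\qquad\text{and}\qquad q_i(y)=f_i(x)\quad(2\le i\le n)
\]
are constant on $\xi$ as well.

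The quadratic forms $y_0^2,y_1^2,q_2,\dots,q_n$ have no common zero other than the origin. So one of them, say $Q$, satisfies $Q(c)\ne0$. From $Q(y)=Q(c)u^2$ we get that $u^2$ is constant, and therefore all the products $y_iy_{i'}$ are constant on $\xi$. Thus every regular function on the affine variety $X_1$ is constant on $\xi$. This is impossible for a subscheme of length two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} c)]
We have $K_X+mA=\calo_X(k+m,\ n+1+mn)$. The parity $n+1+mn$ is odd if $n$ is even, and also if $n$ and $m$ are both odd. In these cases $K_X+mA=L_m$, and Propositions \ref{notnormal} and \ref{veryample} apply.
\end{proof}

\section{Results on deformations}\label{deformations}

The rank of a multiplication map may well increase under deformation. The next proposition shows that for the varieties above the obstruction survives. It completes the proof of Theorem \ref{main}.

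\begin{prop}\label{deform}
Let $\phi:\mathcal X\to T$ be a proper smooth family over a reduced complex space, with fibre $X_0=X$ over $0\in T$. After shrinking $T$, the bundles $H$ and $\eta$ extend to $\mathcal X$, and for $n+2\le m\le2^{n-1}+n/2$ the conclusions of Propositions \ref{notnormal} and \ref{veryample} hold on every fibre $X_t$. The formula of Theorem \ref{main} {\rm b)} also holds on $X_t$.
\end{prop}

\begin{proof}
By Lemma \ref{quot} we have $H^1(\calo_X)=H^2(\calo_X)=0$, because $n\ge3$. If $T$ is a small contractible Stein neighbourhood of $0$, the exponential sequence gives
\[
\Pic(\mathcal X)\simeq H^2(\mathcal X,\ZZ)\simeq H^2(X,\ZZ)\simeq\Pic(X).
\]
So $H$ and $\eta$ extend, the square of the extension of $\eta$ is trivial, and the relative canonical bundle is given by the same formula as $K_X$. Extending the trivialization of $2\eta$, we obtain line bundles $\calo_{\mathcal X}(\lambda)$, $\lambda\in\Lambda$, together with multiplication maps extending those on $X$.

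Only the finitely many degrees $\lambda$ of weight between $0$ and $2k+2^n+n$ will occur, so $T$ can be shrunk to suit all of them. Since $H^1(\calo_X(\lambda))=0$, the sheaves $\mathcal R_\lambda=\phi_*\calo_{\mathcal X}(\lambda)$ are locally free with fibres $H^0(\calo_{X_t}(\lambda))$. Extend the sections $x_j$ and $y_i$ to $\mathcal X$. We get maps of vector bundles
\[
P_\lambda\otimes\calo_T\lra\mathcal R_\lambda ,
\]
which are onto at $0$ and hence near $0$. Their kernels $\mathcal I_\lambda$ are subbundles whose fibres at $0$ are the graded pieces of the ideal $(F_1,\dots,F_n)$. Extend $F_i$ to a section $F_{i,t}$ of $\mathcal I_{(2b_i,0)}$. The multiples of the $F_{i,t}$ span $\mathcal I_\lambda$ at $0$, and hence near $0$. Therefore, for small $t$,
\[
H^0(\calo_{X_t}(\lambda))=\bigl(P/(F_{1,t},\dots,F_{n,t})\bigr)_\lambda
\]
in all the degrees considered.

The forms $f_{i,t}(x)=-F_{i,t}(x,0)$ have degree $2b_i$, and for small $t$ their only common zero is the origin. The proof of Proposition \ref{notnormal} now applies to $X_t$, with $f_{i,t}$ in place of $f_i$. Finally all sections of $L_m$ extend to $\mathcal X$. They embed $X_0$, so they embed the nearby fibres.
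\end{proof}

\section{Mukai's conjecture in Picard number one}\label{mukai}

We return to the questions raised in the introduction.

\begin{cor}\label{cormukai}
For every $n\ge3$ there are infinitely many deformation types of smooth projective $n$-folds $X$ of Picard number one, with $K_X$ ample, which carry an ample line bundle $A$ such that $K_X+(n+2)A$ and $K_X+(2^{n-1}+1)A$ are very ample and not projectively normal. On these manifolds Mukai's conjecture fails for every $p$ with $0\le p\le2^{n-1}-n/2-2$.
\end{cor}

\begin{proof}
For $n\ge3$ both $m=n+2$ and $m=2^{n-1}+1$ satisfy the conditions of Theorem \ref{main} c). Different values of $s$ give different values of $K_X^n=k^n$. For the last assertion take $m=n+2+p$, and write $L_m=K_X+mH+B$, where the nef bundle $B$ is $0$ or $\eta$. By Proposition \ref{notnormal}, $L_m$ does not satisfy $N_p$.
\end{proof}

By the theorem of Angehrn and Siu \cite{AS}, $K_X+D$ is globally generated if $D$ is ample and $D^{\dim V}\cdot V>\binom{n+1}{2}^{\dim V}$ for all subvarieties $V$ of positive dimension. No criterion of this kind with a subexponential constant can hold for projective normality.

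\begin{cor}
Let $n\ge3$ and let $c>0$ have the following property: on every smooth projective $n$-fold $X$ of Picard number one, $K_X+D$ is projectively normal whenever $D$ is ample and $D^{\dim V}\cdot V\ge c^{\dim V}$ for all subvarieties $V\subset X$. Then $c>2^{n-1}+\lfloor n/2\rfloor$.
\end{cor}

\begin{proof}
Let $m=2^{n-1}+\lfloor n/2\rfloor$ and $D=L_m-K_X$. Then $D$ is numerically equivalent to $mH$, so $D^{\dim V}\cdot V\ge m^{\dim V}$ for all $V$. By Proposition \ref{notnormal}, $K_X+D$ is not projectively normal.
\end{proof}

\begin{rem}
For $n$ even the bundle $A$ of Theorem \ref{main} is $H$, and the base scheme of $|A|$ is one reduced point. Thus the hypothesis that $A$ be base point free, under which the linear bound of \cite{BL} is stated, cannot be relaxed even by a single simple base point. Any bound valid for such line bundles must exceed $2^{n-1}+n/2$ in even dimension $n\ge4$.
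\end{rem}

\end{document}
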